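\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{thm-restate}

\newcommand{\co}{\colon\thinspace}
\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CAT}{\ensuremath{\operatorname{CAT}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}

\title[Free subgroups with two double cosets]{Free subgroups of hyperbolic groups with two double cosets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely presented subgroup of a hyperbolic group need not have bounded packing. We prove: some hyperbolic one-relator group has a finitely generated free subgroup of infinite index with only two double cosets; every strictly ascending HNN extension of a non-abelian free group of finite rank has a finitely generated free subgroup without bounded packing; and every non-cyclic torsion-free hyperbolic group fails to have bounded packing in some hyperbolic group.
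\end{abstract}

\maketitle

\section{Introduction}

Sageev's construction \cite{Sageev95} turns a codimension-one subgroup $H$ of a group $G$ into an action of $G$ on a \CAT$(0)$ cube complex. The dimension of this complex is governed by how many cosets of $H$ can be close to one another. For quasi-convex subgroups of hyperbolic groups the required bound was proved by Gitik--Mitra--Rips--Sageev \cite{GMRS} (see also \cite{Sageev97} and \cite[Theorem 4.8]{HW}), and it is one of the foundations of the cubulation of hyperbolic groups. Hruska and Wise \cite{HW} isolated the relevant property under the name \emph{bounded packing} (see Definition~\ref{def:BP} below).

Bounded packing has since been established for separable subgroups \cite{Yang}, and under several generalizations of quasi-convexity \cite{HW,AMST,Tran,HHP}. It can also fail. Rubinstein and Wang \cite{RW} found a $\pi_1$--injective surface in a graph manifold whose lifts to the universal cover pairwise intersect. Sardar \cite{Sardar} found finitely generated subgroups of $F_2\times F_2$, and finitely presented subgroups of \CAT$(0)$ groups, without bounded packing. In hyperbolic groups, examples are obtained by taking preimages under the Rips construction \cite{Rips}; see \cite[\S2]{HW} and \cite{Cornulier}. This gives finitely generated subgroups, but does not give finite presentations for them.

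These results leave open whether quasi-convexity can be replaced, inside a hyperbolic group, by a hypothesis on the subgroup alone. To our knowledge, it was not known whether bounded packing holds for all finitely presented subgroups of hyperbolic groups, for all hyperbolic subgroups, or even for all finitely generated free subgroups. In this paper we answer all three questions in the negative.

Before stating the results, we recall the definition.

\begin{definition}\cite{HW}\label{def:BP}
Let $G$ be a finitely generated group with a word metric. A subgroup $H\le G$ has \emph{bounded packing} in $G$ if for each $D$ there is an $n$ so that among any $n$ distinct left cosets of $H$, some two are at distance greater than $D$.
\end{definition}

This property does not depend on the word metric. The most extreme way for it to fail is for a subgroup of infinite index to have just two double cosets, since then all of its cosets are uniformly close. Our main result, proved in Section~\ref{s:one-relator}, says that this happens for a free subgroup. An action on an infinite set is \emph{highly transitive} if it is transitive on ordered $k$--tuples of distinct points for every $k$.

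\begin{restatable}{theorem}{Main}\label{t:main}
There is a one-relator $C'(1/6)$ group $G=\langle a,b\mid w\rangle$ with a highly transitive action on an infinite set, so that a point stabilizer $H$ is free of rank $23$ and
\[ G=H\sqcup HaH. \]
In particular, $H$ has infinite index, and any two distinct cosets of $H$ are at distance $1$. The group $G$ is hyperbolic, virtually compact special, and (finitely generated free)-by-cyclic.
\end{restatable}

For comparison, Gitik and Rips \cite{GR} proved that the double cosets of a quasi-convex subgroup of infinite index in a non-elementary hyperbolic group grow exponentially. Theorem~\ref{t:main} also has no analogue for fibered hyperbolic $3$--manifolds. There, every finitely generated subgroup is separable \cite{Agol}, and so has bounded packing \cite{Yang}.

The action in Theorem~\ref{t:main} gives the following result, also proved in Section~\ref{s:one-relator}. It shows that the dimension bound in Sageev's construction is lost when ``quasi-convex'' is replaced by ``free of finite rank''.

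\begin{restatable}{cor}{Cube}\label{c:cube}
There is a hyperbolic group acting on an infinite-dimensional \CAT$(0)$ cube complex, transitively on vertices and on hyperplanes, so that any two distinct hyperplanes cross and hyperplane stabilizers are free of finite rank.
\end{restatable}

The relator in Theorem~\ref{t:main} is built for the purpose, but free subgroups without bounded packing are common. The next result is proved in Section~\ref{s:HNN}.

\begin{restatable}{theorem}{Asc}\label{t:asc}
Let $F$ be free of finite rank $r\ge 2$, and let $\varphi\co F\to F$ be an injective homomorphism which is not surjective. Then
\[ G=\langle F,t\mid t\inv ft=\varphi(f) \text{ for } f\in F\rangle \]
has a free subgroup of rank $r+1$ without bounded packing.
\end{restatable}

In Section~\ref{s:HNN} we also deduce that, among torsion-free hyperbolic groups, only the cyclic groups have bounded packing for intrinsic reasons.

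\begin{restatable}{theorem}{Every}\label{t:every}
A torsion-free hyperbolic group has bounded packing in every hyperbolic group containing it if and only if it is cyclic.
\end{restatable}

In particular, there are examples in which the subgroup is free of rank $2$, or is a closed hyperbolic surface group.

To prove Theorem~\ref{t:main} we fix the action first, and choose the group afterwards. The action is that of Houghton's group \cite{Houghton} on three rays. We find one relation of this action so that, in the corresponding cover of the presentation complex, every $2$--cell has a single outermost edge off a spanning tree, which it can be used to eliminate. Far along each ray this is the elimination behind Brown's algorithm for the Bieri--Neumann--Strebel invariant of a one-relator group \cite{Brown}. We need it to hold on all three rays at once, and also where they meet. Permutation groups containing all finitary permutations were used by Burns--Karrass--Solitar \cite{BKS} to exhibit a non-separable subgroup of a free-by-cyclic group. Our action is not faithful, and we do not know whether there is a faithful action as in Theorem~\ref{t:main}.

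\begin{convention}
Groups act on sets on the right, and words are read from left to right. A free group has a single, possibly trivial, basis element when we call it cyclic; that is, the trivial group counts as cyclic.
\end{convention}

\section{Preliminaries}\label{s:prelim}

This section records the standard results that we use.

\subsection{Double cosets and packing}

For $H\le G$ and $g_1,g_2\in G$, the distance between $g_1H$ and $g_2H$ is the length of a shortest element of $Hg_1\inv g_2H$. This has the following immediate consequence.

\begin{lemma}\label{l:packing}
Suppose that $g_1H,g_2H,\ldots$ are infinitely many distinct cosets, and that there is $g\in G$ so that $g_i\inv g_j\in HgH$ whenever $i<j$. Then these cosets are pairwise at distance at most $|g|$, and $H$ does not have bounded packing in $G$.
\end{lemma}

\subsection{One-relator groups}

Let $w$ be a cyclically reduced word in $a,b$ which is not a proper power. A \emph{piece} is a word which occurs in two different positions in the cyclic words $w$ and $w\inv$. The word $w$ satisfies $C'(1/6)$ if each piece has length less than $|w|/6$.

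\begin{theorem}\label{t:sc}
If $w$ satisfies $C'(1/6)$ then $\langle a,b\mid w\rangle$ is hyperbolic and virtually compact special.
\end{theorem}

Hyperbolicity follows from Dehn's algorithm \cite[Chapter V]{LS}. The group is cocompactly cubulated by Wise \cite{Wise}, and hence virtually compact special by Agol \cite[Theorem 1.1]{Agol}.

\begin{theorem}\cite[\S4]{Brown} \textup{(see also \cite{DT})}\label{t:Brown}
Let $G=\langle a,b\mid w\rangle$, where $w=\ell_1\cdots\ell_m$ is cyclically reduced, and let $\chi\co G\to\Z$ be a homomorphism with $\chi(a),\chi(b)\ne0$. If the sequence $\chi(\ell_1\cdots\ell_i)$, $1\le i\le m$, attains its maximum exactly once and its minimum exactly once, then $\ker\chi$ is free of finite rank.
\end{theorem}

\subsection{Free groups and amalgams}

\begin{theorem}\cite{Hall}\label{t:Hall}
A finitely generated subgroup of a free group is a free factor of a finite-index subgroup.
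\end{theorem}

\begin{proposition}\label{p:malnormal}
A non-cyclic torsion-free hyperbolic group contains a malnormal quasi-convex free subgroup of each finite rank.
\end{proposition}
\begin{proof}
For rank $2$ this is a theorem of Kapovich \cite{Kapovich}. The free group of rank $2$ has malnormal subgroups of each finite rank \cite{Jitsukawa}, and these are quasi-convex in it. Both malnormality and quasi-convexity are transitive.
\end{proof}

\begin{proposition}\label{p:amalgam}
Let $G$ and $K$ be hyperbolic groups with a common subgroup $H$ which is malnormal and quasi-convex in $K$. Then $G*_HK$ is hyperbolic.
\end{proposition}
\begin{proof}
The group $K$ is hyperbolic relative to $H$ by \cite[Theorem 7.11]{Bowditch}, so $G*_HK$ is hyperbolic relative to $G$ by \cite[Theorem 0.1]{Dahmani}. A finitely generated group which is hyperbolic relative to a hyperbolic subgroup is hyperbolic \cite[Corollary 2.41]{Osin}.
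\end{proof}

Note that Proposition~\ref{p:amalgam} places no condition on how $H$ sits in $G$.

\section{Basic properties of the action on three rays}\label{s:rays}

Let $\Omega=\{(n,i)\mid n\ge1,\ i\in\{0,1,2\}\}$. The \emph{height} of $(n,i)$ is $n$, and the \emph{ray} $\Omega_i$ is the set of points with second coordinate $i$. The free group $F(a,b)$ acts on $\Omega$ by
\begin{align*}
(n+1,0)\cdot a&=(n,0), & (n+1,0)\cdot b&=(n,0),\\
(1,0)\cdot a&=(1,1), & (1,0)\cdot b&=(1,2),\\
(n,1)\cdot a&=(n+1,1), & (n,1)\cdot b&=(n,1),\\
(n,2)\cdot a&=(n,2), & (n,2)\cdot b&=(n+1,2).
\end{align*}
Thus $a$ translates the line $\Omega_0\cup\Omega_1$ and fixes $\Omega_2$, while $b$ translates the line $\Omega_0\cup\Omega_2$ and fixes $\Omega_1$.

\subsection{Relations}

Let $\tau=aba\inv b\inv$. One checks directly that $\tau$ exchanges $(1,0)$ and $(2,0)$, and fixes all other points.

\begin{lemma}\label{l:HT}
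Every finitely supported permutation of $\Omega$ is induced by an element of $F(a,b)$. In particular, the action is highly transitive.
\end{lemma}
\begin{proof}
The conjugates of $\tau$ by powers of $a$ and of $b$ give all transpositions of adjacent points on the two lines. These generate the group of finitely supported permutations.
\end{proof}

\begin{notation}
Let $\sigma=a^{-2}\tau a^2=a\inv ba\inv b\inv a^2$, and define the reduced words
\begin{align*}
p&=(a\tau a\inv)(b\tau\inv b\inv)=a^2ba\inv b\inv a\inv b^2ab\inv a\inv b\inv,\\
q&=\sigma b\inv\sigma\inv b=a\inv ba\inv b\inv a^2b\inv a^{-2}bab\inv ab,\\
x&=\tau^2=(aba\inv b\inv)^2,\\
y&=b\inv\tau^{-2}b=(ab\inv a\inv b)^2.
\end{align*}
Their lengths are $12$, $14$, $8$ and $8$.
\end{notation}

\begin{lemma}\label{l:relations}
Each of $p,q,x,y$ acts trivially on $\Omega$.
\end{lemma}
\begin{proof}
Both $a\tau a\inv$ and $b\tau b\inv$ act as the transposition of $(2,0)$ and $(3,0)$, which deals with $p$. The element $\sigma$ acts as the transposition of $(1,1)$ and $(2,1)$. Both points are fixed by $b$, which deals with $q$. Finally, $\tau$ acts as an involution.
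\end{proof}

\subsection{The Schreier graph}

Let $\Theta$ be the Schreier graph of the action. It has vertex set $\Omega$, and each $\omega\in\Omega$ is the initial vertex of an $a$--edge ending at $\omega\cdot a$ and of a $b$--edge ending at $\omega\cdot b$. Along an edge the height changes by at most $1$. A word, not necessarily reduced, can be \emph{read} from any vertex to give an edge path.

\begin{definition}
The \emph{marked edges} of $\Theta$ are
\begin{enumerate}
\item the $b$--edge $e(n,0)$ from $(n,0)$ to $(n-1,0)$, for $n\ge2$;
\item the $b$--loop $e(n,1)$ at $(n,1)$, for $n\ge1$; and
\item the $a$--loop $e(n,2)$ at $(n,2)$, for $n\ge1$.
\end{enumerate}
The \emph{height} of $e(n,i)$ is $n$, which is the greatest height of an endpoint.
\end{definition}

The unmarked edges form a spanning tree, namely an infinite tripod centered at $(1,0)$. We therefore identify $\pi_1(\Theta,(1,0))$ with the free group on the marked edges.

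\begin{lemma}\label{l:loops}
Let $m\ge1$.
\begin{enumerate}
\item\label{i:p} For $i=1,2$, the loop obtained by reading $p$ from $(m,i)$ stays at heights at most $m+2$. It crosses $e(m+2,i)$ exactly once, and crosses no other marked edge of that height.
\item\label{i:q} The loop obtained by reading $q$ from $(m,0)$ stays at heights at most $m+3$. It crosses $e(m+3,0)$ exactly once, and crosses no other marked edge of that height.
\item\label{i:crude} The loop obtained by reading one of $p,q,x^{\pm1},y^{\pm1}$ from any vertex of height $m$ stays at heights at most $m+7$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $(\alpha,\beta)$ for the exponent sums of $a$ and $b$ in a word. On the successive non-empty prefixes of $p$ these are
\begin{equation}\label{eq:p}
\begin{gathered}
(1,0),\ (2,0),\ (2,1),\ (1,1),\ (1,0),\ (0,0),\\
(0,1),\ (0,2),\ (1,2),\ (1,1),\ (0,1),\ (0,0).
\end{gathered}
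\end{equation}
Since $\alpha\ge0$ throughout, the loop read from $(m,1)$ stays in $\Omega_1$, at height $m+\alpha$. We have $\alpha\le2$, and exactly one letter $b^{\pm1}$ is read while $\alpha=2$. In the same way, the loop read from $(m,2)$ stays in $\Omega_2$, at height $m+\beta\le m+2$, and exactly one letter $a^{\pm1}$ is read while $\beta=2$. This proves Item~\eqref{i:p}.

On the successive non-empty prefixes of $q$, the values of $\gamma=-(\alpha+\beta)$ are
\[ 1,\ 0,\ 1,\ 2,\ 1,\ 0,\ 1,\ 2,\ 3,\ 2,\ 1,\ 2,\ 1,\ 0. \]
Since $\gamma\ge0$ throughout, the loop read from $(m,0)$ stays in $\Omega_0$, at height $m+\gamma$. It visits $(m+3,0)$ once. It arrives by the ninth letter of $q$, which is $a\inv$, and leaves by the tenth, which is $b$. This proves Item~\eqref{i:q}.

Item~\eqref{i:crude} holds because these loops have length at most $14$.
\end{proof}

\section{One-relator groups with free point stabilizers}\label{s:one-relator}

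In this section we prove Theorem~\ref{t:main} and Corollary~\ref{c:cube}. The relator is a product of two words. The first makes the point stabilizers free, and the second gives small cancellation. The first is the (unreduced) word
\[ w_0=(a^6pa^{-6})\,(b^6pb^{-6})\,(a^{-5}qa^5), \]
which has $72$ letters.

\subsection{Stabilizers of points}

For any word $v$ in $x^{\pm1},y^{\pm1}$, the word $w_0v$ acts trivially on $\Omega$ by Lemma~\ref{l:relations}. Hence the action of $F(a,b)$ descends to
\[ G_v=\langle a,b\mid w_0v\rangle. \]

\begin{lemma}\label{l:top}
The loop obtained by reading $w_0v$ from $(n,i)$ crosses $e(n+8,i)$ exactly once. Every other marked edge that it crosses has height at most $n+7$.
\end{lemma}
\begin{proof}
Let $\omega=(n,i)$. Each of the three factors of $w_0$, and each factor $x^{\pm1}$ or $y^{\pm1}$ of $v$, is read as a loop based at $\omega$. The loops coming from $v$ stay at heights at most $n+7$ by Lemma~\ref{l:loops}.\eqref{i:crude}.

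Consider a factor $uzu\inv$ of $w_0$, where $(u,z)$ is $(a^6,p)$, $(b^6,p)$ or $(a^{-5},q)$. Call these the factors of \emph{type} $1$, $2$ and $0$, respectively. Since $u$ is a power of one generator, the path reading $u$ from $\omega$ attains its greatest height at one of its endpoints.

First suppose that the factor has type $i$. Then $u$ moves $\omega$ out along $\Omega_i$, crossing only unmarked edges. If $i\in\{1,2\}$ then $p$ is read from $(n+6,i)$, and if $i=0$ then $q$ is read from $(n+5,0)$. By Lemma~\ref{l:loops}, in either case $e(n+8,i)$ is crossed exactly once, and all other marked edges crossed are lower.

Now suppose that the factor does not have type $i$. If $\omega\cdot u$ has height at most $n$, then the whole loop stays at heights at most $n+7$ by Lemma~\ref{l:loops}.\eqref{i:crude}. This covers the cases in which $u$ fixes $\omega$, or moves $\omega$ inwards along $\Omega_i$ without leaving $\Omega_i$. Two cases remain.
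\begin{enumerate}
\item We have $i=0$ and $n\le6$, and the factor has type $j\in\{1,2\}$. Then $\omega\cdot u=(7-n,j)$. By Lemma~\ref{l:loops}.\eqref{i:p}, reading $p$ from this vertex reaches height at most $9-n$.
\item We have $i=1$ and $n\le5$, and the factor has type $0$. Then $\omega\cdot u=(6-n,0)$. By Lemma~\ref{l:loops}.\eqref{i:q}, reading $q$ from this vertex reaches height at most $9-n$.
\end{enumerate}
Since $n\ge1$ we have $9-n\le n+7$, as required.
\end{proof}

\begin{proposition}\label{p:free}
For any word $v$ in $x^{\pm1},y^{\pm1}$, the stabilizer of $(1,0)$ in $G_v$ is free of rank $23$.
\end{proposition}
\begin{proof}
The action is transitive, so the stabilizer is the fundamental group of the associated cover of the presentation complex of $G_v$. This cover has $1$--skeleton $\Theta$. It has one $2$--cell for each $\omega\in\Omega$, attached along the loop reading $w_0v$ from $\omega$. Let $E=\pi_1(\Theta,(1,0))$, and let $R(\omega)\in E$ be the word listing, with signs, the marked edges crossed by this loop. The stabilizer is the quotient of $E$ by the normal closure of the elements $R(\omega)$.

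Let $E_m$ be the free factor of $E$ generated by the marked edges of height at most $m$. By Lemma~\ref{l:top},
\[ R(n,i)=U\,e(n+8,i)^{\pm1}\,V\qquad\text{for some } U,V\in E_{n+7}. \]
The marked edges of height $n+8$ are precisely the three edges $e(n+8,i)$. It follows that, for each $n\ge1$, any basis of $E_{n+7}$ together with $R(n,0)$, $R(n,1)$ and $R(n,2)$ is a basis of $E_{n+8}$. By induction, and because $E=\bigcup_mE_m$, the marked edges of height at most $8$ together with all of the $R(\omega)$ form a basis of $E$.

The stabilizer is therefore isomorphic to $E_8$, which is free of rank $7+8+8=23$.
\end{proof}

\subsection{The choice of relator}

We now fix
\[ v=y^{20}\,x^{101}\,y\,x^{102}\,y\cdots y\,x^{199}\,y\,x^{200}\,y^{20}, \]
and let $w$ be a cyclic reduction of $w_0v$. Thus $G_v=\langle a,b\mid w\rangle$.

\begin{lemma}\label{l:sc}
The word $w$ is not a proper power, and satisfies $C'(1/6)$.
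\end{lemma}
\begin{proof}
Both $x$ and $y$ begin with $a$ and end with $b^{\pm1}$, so $v$ is reduced. The subwords of length two in positive powers of $x$, and in positive powers of $y$, form the sets
\[ \mathcal X=\{ab,\ ba\inv,\ a\inv b\inv,\ b\inv a\}\quad\text{and}\quad \mathcal Y=\{ab\inv,\ b\inv a\inv,\ a\inv b,\ ba\}. \]
These sets are disjoint, and inversion exchanges them.

In cyclically reducing $w_0v$, at most $72$ letters of $v$ cancel against letters of $w_0$. If nothing of $w_0$ is left, then the two ends of $v$ meet, and at most one more pair of letters cancels, because $\mathcal Y\cap\mathcal Y\inv=\emptyset$. Since $|y^{20}|=160$, each subword $yx^jy$ of $v$, for $101\le j\le200$, survives in $w$. In particular $|w|>80000$. In the cyclic word $w$, consecutive blocks $x^j$ are separated by at most $160+72+160=392$ letters.

A \emph{run} in a cyclic word is a maximal subword all of whose subwords of length two lie in $\mathcal X$. Call a run \emph{long} if it has more than $800$ letters. In $yx^jy$, the block $x^j$ is preceded by $b$ and followed by $ab\inv$, so the run containing it is $x^ja$. Hence the long runs of $w$ have lengths $8j+1$ for $101\le j\le200$, and each length occurs once. In particular, $w$ is not a proper power. The word $w\inv$ has no long run. Indeed, the inverse of such a run would be a subword of $w$ with more than $800$ letters and with no subword in $\mathcal X$, which is impossible by the previous paragraph.

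It follows that a piece cannot contain a long run together with the letter on each side of it. A piece occurring in $w$ therefore meets at most two long runs, and so has length at most $2\cdot1601+3\cdot392<4400$. The inverse of a piece is a piece, so this bound holds for all pieces. Since $6\cdot4400<80000$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:fibered}
The homomorphism $\chi\co G_v\to\Z$ with $\chi(a)=1$ and $\chi(b)=-2$ has free kernel of finite rank.
\end{lemma}
\begin{proof}
The exponent sums of $w_0v$ are zero, so $\chi$ is defined. Consider the values of $\chi$ on prefixes. For $p$, the list \eqref{eq:p} shows that they lie in $[-4,2]$. The value $2$ occurs only at $(\alpha,\beta)=(2,0)$, between the letters $a$ and $b$. The value $-4$ occurs only at $(0,2)$, between the letters $b$ and $a$. For $q$ we have $-2\le\alpha\le0$ and $|\beta|\le1$, so the values lie in $[-4,2]$. For $x$ and $y$ they lie in $[-2,3]$.

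Hence the values on prefixes of $w_0v$ lie in $[0,8]$ along the first factor of $w_0$, in $[-16,0]$ along the second, in $[-9,0]$ along the third, and in $[-2,3]$ along $v$. The maximum $8$ and the minimum $-16$ are each attained once. They are attained at vertices which the path of $w_0v$ in the grid $\Z^2$ visits once, and at which it turns a corner. The two edges at such a corner are each traversed only once, so they are not removed by cyclic reduction. Thus Theorem~\ref{t:Brown} applies to $w$.
\end{proof}

We can now prove the main result, which we restate.

\Main*
\begin{proof}
Let $G=G_v$, and let $H$ be the stabilizer of $(1,0)$. By Lemma~\ref{l:sc} and Theorem~\ref{t:sc}, $G$ is a $C'(1/6)$ group, and is hyperbolic and virtually compact special. It is (finitely generated free)-by-cyclic by Lemma~\ref{l:fibered}. The action on $\Omega$ is highly transitive by Lemma~\ref{l:HT}, and $H$ is free of rank $23$ by Proposition~\ref{p:free}.

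The double cosets of $H$ correspond to the $H$--orbits in $\Omega$. There are two of these, by $2$--transitivity. Since $a$ moves $(1,0)$, we have $G=H\sqcup HaH$. Therefore $g_1\inv g_2\in HaH$ whenever $g_1H\ne g_2H$, and so these cosets are at distance $1$.
\end{proof}

\subsection{An infinite-dimensional cube complex}

We restate the corollary before proving it.

\Cube*
\begin{proof}
Let $G$ be as above, and let $\mathcal V$ be the set of subsets $Z\subseteq\Omega$ for which the symmetric difference $Z\triangle\Omega_1$ is finite. Since $\Omega_1\cdot a=\Omega_1\smallsetminus\{(1,1)\}$ and $\Omega_1\cdot b=\Omega_1$, the group $G$ acts on $\mathcal V$.

Let $C$ be the cube complex with vertex set $\mathcal V$ whose cubes have vertex sets $\{Z\triangle S\mid S\subseteq T\}$, for $Z\in\mathcal V$ and finite $T\subset\Omega$. This is an increasing union of cubes, each a face of the next, so it is an infinite-dimensional \CAT$(0)$ cube complex. It has one hyperplane for each $\omega\in\Omega$, dual to the edges joining $Z$ to $Z\triangle\{\omega\}$. Any two of these cross, and $G$ permutes them as it permutes $\Omega$. Hence there is one orbit of hyperplanes, and their stabilizers are the conjugates of $H$.

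Finally, let $Z\in\mathcal V$ and let $m=|\Omega_1\smallsetminus Z|-|Z\smallsetminus\Omega_1|$. The set $Z'=\Omega_1\cdot a^m$ satisfies $|Z'\smallsetminus Z|=|Z\smallsetminus Z'|$, so a finitely supported permutation takes $Z'$ to $Z$. By Lemma~\ref{l:HT}, the action on $\mathcal V$ is transitive.
\end{proof}

\section{Ascending HNN extensions and amalgams}\label{s:HNN}

In this section we prove Theorems~\ref{t:asc} and \ref{t:every}.

\subsection{Ascending HNN extensions}

Here we do not control all of the double cosets. Instead, we find an element whose positive powers all lie in a single double coset.

\Asc*
\begin{proof}
The subgroup $\varphi(F)$ is a proper subgroup of $F$ of the same rank $r\ge2$, so it has infinite index by Schreier's formula. By Theorem~\ref{t:Hall}, $F$ has a finite-index subgroup $\varphi(F)*D$, and $D\ne\{1\}$. Choose a nontrivial $k\in D$, and set
\[ L=k\varphi(F)k\inv,\qquad H=\langle L,t\rangle,\qquad g=tk\inv. \]
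The subgroups $L$ and $\varphi(F)$ generate their free product. Also $g\inv Fg=L\le F$, and so
\begin{equation}\label{eq:conj}
g^{-n}Fg^n\le L\le H\qquad\text{for all }n\ge1.
\end{equation}

We first show that $H$ is free of rank $r+1$. For $n\in\Z$ let $L_n=t^{-n}Lt^n$. We claim that $L_0,\ldots,L_m$ generate their free product, for each $m\ge0$. Indeed, suppose this holds for $m-1$. Conjugating by $t$ shows that $L_1,\ldots,L_m$ generate their free product, and this group lies in $\varphi(F)$. Since $L_0=L$ and $\varphi(F)$ generate their free product, the claim follows for $m$. Conjugating by powers of $t$, we see that the whole family $(L_n)_{n\in\Z}$ generates its free product.

The kernel of the natural map $L*\langle t\rangle\to H$ consists of elements in which $t$ has exponent sum zero. In $L*\langle t\rangle$, such elements form the free product of the conjugates $t^{-n}Lt^n$, on which we have just shown the map to be injective. Hence $H\cong L*\langle t\rangle$ is free of rank $r+1$.

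Next we show that the cosets $g^iH$ are distinct. If $g^n\in H$ for some $n\ge1$ then \eqref{eq:conj} gives $F\le H$, and so $H=G$. A basis of $F$ together with $t$ is then a generating set of size $r+1$ for a free group of rank $r+1$, and hence a basis. This contradicts the defining relations of $G$.

Finally, $t=gk$, so by \eqref{eq:conj} we have
\[ tg^n=g^{n+1}\,(g^{-n}kg^n)\in g^{n+1}H\qquad\text{for all }n\ge1. \]
Since $t\in H$, it follows that $Hg^{n+1}H=Hg^nH$. Therefore $g^n\in HgH$ for all $n\ge1$, and Lemma~\ref{l:packing} applies to the cosets $g^iH$.
\end{proof}

\subsection{Prescribing the subgroup}

To pass from one free subgroup to an arbitrary hyperbolic subgroup we amalgamate along a malnormal free subgroup. This device was used by Kapovich \cite{Kapovich} for the failure of quasi-convexity, and by Matsuda--Oguni \cite{MO} for the failure of Cannon--Thurston maps.

\Every*
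\begin{proof}
A cyclic subgroup of a hyperbolic group is quasi-convex, and so has bounded packing by \cite[Theorem 4.8]{HW}.

Conversely, let $K$ be a non-cyclic torsion-free hyperbolic group, and let $H\le G$ be as in Theorem~\ref{t:main}. By Proposition~\ref{p:malnormal} we may identify $H$ with a malnormal quasi-convex subgroup of $K$. The amalgam $G*_HK$ is hyperbolic by Proposition~\ref{p:amalgam}, and in it we have $G\cap K=H$.

Let $g_1H,g_2H,\ldots$ be the distinct cosets of $H$ in $G$. Then the cosets $g_iK$ are distinct, and $g_i\inv g_j\in HaH\subseteq KaK$ for $i\ne j$. By Lemma~\ref{l:packing}, $K$ does not have bounded packing in $G*_HK$.
\end{proof}

\end{document}
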